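\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=cyan]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bu}{\mathbf u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}

\title{Maximizing the first Steklov eigenvalue on finitely-connected tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 58J50, 31A15, 52C05, 53A10}
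\keywords{Steklov eigenvalue; finitely-connected torus; extremal metric; triangular lattice; crystallization; free boundary minimal surface}

\begin{document}

\begin{abstract}
In this paper, we determine the surface of genus one with $b$ boundary components that maximizes the first normalized Steklov eigenvalue, for every sufficiently large $b$ of the form $m^2+mn+n^2$. The maximizer is unique. It is an equilateral flat torus from which $b$ congruent holes, placed exactly on a triangular lattice, have been removed. No symmetry is assumed of the competitors. We compute the maximal eigenvalue with an error of order $b^{-3}\log b$, and we show that for all other large $b$ the supremum falls short of this formula by at least a constant times $b^{-2}$.
\end{abstract}

\maketitle

\section{Introduction}
The Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ of a compact surface $\Omega$ are the numbers $\sigma$ for which some nonzero harmonic function satisfies $\partial_nu=\sigma u$ on $\partial\Omega$. Surfaces that maximize $\sigma_1|\partial\Omega|$ in a given topological class generate free boundary minimal surfaces in Euclidean balls \cite{FS}, and they have been studied numerically in genus zero \cite{OKO} and genus one \cite{CO}. Kao, Osting, and Oudet \cite{KOO} developed series representations of harmonic functions on \emph{finitely-connected tori}, that is, flat tori with finitely many holes, and proposed the extremal Steklov problem for these domains. \emph{Our goal is to solve this problem exactly, among all Riemannian metrics, for infinitely many numbers of holes.}

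\subsubsection*{Extremal surfaces.}
Let $\Sigma(b)$ be the supremum of $\sigma_1|\partial\Omega|$ over all compact, orientable Riemannian surfaces of genus one with $b$ boundary components. Two surfaces are \emph{$\sigma$-homothetic} if they are related by a conformal or anticonformal diffeomorphism that multiplies boundary arclength by a constant. Such surfaces have the same value of $\sigma_1|\partial\Omega|$.

Maximizers have been identified for the disk by Weinstock \cite{We}, and for the annulus and the M\"obius band by Fraser and Schoen \cite{FS}. In genus one they are known to exist \cite{KKMS}, and Chen and Osting \cite{CO} have computed local maximizers for small $b$. We are not aware of a surface with three or more boundary components, of any genus, for which the maximizer has been identified. \emph{Our main result is that the holes of the maximizer crystallize.}

\begin{thm}\label{t:main}
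There is a number $b_0$ with the following property. Suppose that $b\ge b_0$ can be written as
\begin{equation}\label{e:loesch}
b=m^2+mn+n^2,\qquad m\ge n\ge0,
\end{equation}
with $m,n\in\Z$, and take the representation in which $n$ is largest. Then $\Sigma(b)$ is attained by exactly one surface, up to $\sigma$-homothety. This surface is a finitely-connected torus
\begin{equation}\label{e:array}
\Omega=\Big(\C\setminus\bigcup_{\ell\in L}(K+\ell)\Big)\Big/\Gamma,\qquad L=\Z+e^{i\pi/3}\Z,\qquad\Gamma=(m+ne^{i\pi/3})L,
\end{equation}
where $K$ is a smooth Jordan domain that is invariant under rotation by $\pi/3$. It is conformally equivalent to a domain of the same form in which $K$ is a disk. The holes occupy a fraction $(1+o(1))\pi/(\sqrt3\,b)$ of the torus, and $\sigma_1$ has multiplicity six.
\end{thm}

Theorem~\ref{t:main} is proved in Section~\ref{s:proof}. We make two comments. First, the conclusion is exact: the holes are not merely close to a lattice, and the conformal class of the torus, the positions and shapes of the holes, and the metric are all free to vary. Secondly, when $b$ has several representations \eqref{e:loesch}, the corresponding arrays differ in eigenvalue by at most $Cb^{-4}$. The best one is the array that is most twisted relative to the period lattice.

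\subsubsection*{The maximal eigenvalue.}
Let $\Lambda=8\pi^2/\sqrt3$ be the first Laplace eigenvalue of the equilateral torus of unit area, which is the largest possible on a torus \cite{Na}. It is known that $\Sigma(b)\to\Lambda$ \cite{GL,KS}. Karpukhin and Stern \cite{KS} proved that $\Lambda-\Sigma(b)$ lies between two constant multiples of $b^{-1}\log b$, and they asked for sharper asymptotics and a description of the maximizers. Define
\begin{equation}\label{e:Eb}
\mathcal E_b=\frac1\Lambda+\frac{\log b+c_1}{4\pi b}+\frac{c_2}{b^2},
\end{equation}
where, in terms of the Gamma function and a Dirichlet $L$-function,
\[
c_1=1+\log\frac{\Lambda}{\Gamma(1/3)^6}\approx-1.093,\qquad c_2=\frac5{4\sqrt3}+\frac{\sqrt3}8L(2,\chi_{-3})\approx0.891.
\]

\begin{thm}\label{t:value}
If $b$ has the form \eqref{e:loesch}, then $1/\Sigma(b)=\mathcal E_b+O(b^{-3}\log b)$ as $b\to\infty$. There is a constant $c>0$ such that $1/\Sigma(b)\ge\mathcal E_b+cb^{-2}$ for all other sufficiently large $b$.
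\end{thm}

The proof of Theorem~\ref{t:value} is also in Section~\ref{s:proof}.

\subsubsection*{Crystallization.}
Our proofs rest on the sharp Fourier minorants for the triangular lattice recently constructed in \cite{OAI}, following the linear programming method of Cohn and Kumar \cite{CK}. That result is computer-assisted and has been formalized in Lean; we state it as Proposition~\ref{p:minorant}. We also use the stability of the inequality of \cite{Na}, proved in \cite{KNPS}. For equal point charges, uniqueness and rigidity of the triangular lattice are studied in \cite{FP,MS}, and local minimality in \cite{Le}; see \cite{Th} for the earlier short-range theory. Exact crystallization of a fixed or slowly growing number of small droplets is obtained in \cite{drop}. A Coulomb-type energy in the Steklov spectrum of perforated manifolds appears in \cite{HV}.

In the Steklov problem the charges are arbitrary positive measures, the sizes of the holes are tied to their number, and the interaction is not pairwise. A single defect changes the eigenvalue by only about $b^{-2}$. We therefore bound the eigenvalue of an arbitrary competitor with an error $o(b^{-2})$, which excludes all defects. We then transplant the exact eigenfunctions of the lattice array to the competitor, which removes the remaining error.

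Section~\ref{s:green} collects the inequalities that we need, and Section~\ref{s:arrays} constructs the lattice arrays. Some open problems are discussed in Section~\ref{s:disc}.

\section{Green's functions and the triangular lattice}\label{s:green}
Here we fix notation and prepare the inequalities used later. We write $[b]=\{1,\dots,b\}$, identify $\C$ with $\R^2$ and $\C^3$ with $\R^6$, and denote the real inner product by a dot. The constants $c,C>0$ do not depend on $b$, and $o(\cdot)$ refers to $b\to\infty$.

Let $T=\C/\Gamma$ have area one and let $\Gamma^*=\{k\colon k\cdot\Gamma\subset2\pi\Z\}$. For a distribution $\nu$ on $T$, put
\[
\hat\nu(k)=\int e^{-ik\cdot x}d\nu,\qquad\|\nu\|_{-s}^2=\sum_{k\ne0}|k|^{-2s}|\hat\nu(k)|^2 .
\]
The Green's function $G=\sum_{k\ne0}|k|^{-2}e^{ik\cdot x}$ satisfies $-\Delta G=\delta_0-1$. Up to an additive constant it is $-\frac1{2\pi}\log|\hat\sigma|$, where $\hat\sigma$ is the modified Weierstrass function used in \cite{KOO}.

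By uniformization \cite{HeS}, every competitor for $\Sigma(b)$ is conformally equivalent to $\Omega=T\setminus D$, where $D$ is a union of disks $D_i=B(x_i,r_i)$, $i\in[b]$, with disjoint closures. Normalized arclength becomes a smooth positive probability measure $\mu=\sum\mu_i$, with $\mu_i$ supported on $\partial D_i$. Then $\sigma_1|\partial\Omega|$ is the largest number $\sigma=\sigma(\Omega,\mu)$ such that
\[
\sigma\int|u-\bar u|^2d\mu\le\int_\Omega|\nabla u|^2\quad\text{for all }u,\qquad\bar u:=\int u\,d\mu .
\]
The next lemma is a version of the Hashin--Shtrikman principle \cite{HaS}.

\begin{lem}\label{l:dual}
Let $f\colon\partial\Omega\to\R^6$ be bounded with $\bar f=0$, and let $\bm\in L^2(T;\R^{6\times2})$ vanish outside $D$. Put $\nu=f\mu-\dv\bm$ and $u=G*\nu$. Then
\[
\frac1\sigma\int|f|^2d\mu\ \ge\ \|\nu\|_{-1}^2-\int|\bm|^2+\cR,\qquad\cR:=\sigma\int|u-\bar u-f/\sigma|^2d\mu .
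\]
\end{lem}

\begin{proof}
We have
\[
\cR+2\int u\cdot f\,d\mu-\frac1\sigma\int|f|^2d\mu=\sigma\int|u-\bar u|^2d\mu\le\int_\Omega|\nabla u|^2\le\int_T\big(|\nabla u|^2-2\bm\cdot\nabla u+|\bm|^2\big),
\]
and $\int u\cdot d\nu=\int_T|\nabla u|^2=\|\nu\|_{-1}^2$.
\end{proof}

Let $L_1$ be a triangular lattice of covolume one, with minimal distance $d$. The shortest vectors of $L_1^*$ have squared length $\Lambda$. Put
\[
H_s(z)=\frac{e^{-|z|^2/4s}}{4\pi s},\qquad Y_s=\int_0^sH_t\,dt,\qquad\Theta(s)=\sum_{\ell\in L_1}H_s(\ell)=\sum_{k\in L_1^*}e^{-s|k|^2}.
\]
Let $W$ be the value at $0$ of $G+\frac1{2\pi}\log|x|$ on $\C/L_1$, and let $Z=\sum_{L_1^*\setminus\{0\}}|k|^{-4}$. Writing $G$ as the time integral of the heat kernel gives
\begin{equation}\label{e:W}
\int_0^\infty\big(H_s(z)-H_s(0)+\Theta(s)-1\big)ds=W-\frac{\log|z|}{2\pi},\qquad\int_0^\infty s\,(\Theta(s)-1)\,ds=Z .
\end{equation}
The optimal radius will be close to $r_0$, where
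\[
r_0^2=\frac{\Lambda}{8\pi^2b^2},\qquad\phi_0=\pi br_0^2,\qquad J=W-\frac{\log(\sqrt b\,r_0)}{2\pi}.
\]
Kronecker's limit formula gives $W=-\frac1{4\pi}\log(2\sqrt3\,\pi^2|\eta|^4)$, where $|\eta|=3^{1/8}\Gamma(1/3)^{3/2}/2\pi$ is the modulus of Dedekind's function at $e^{i\pi/3}$. Also $Z=6\zeta(2)L(2,\chi_{-3})/\Lambda^2$. Hence $4\pi J=\log b+c_1-1$, and \eqref{e:Eb} reads
\begin{equation}\label{e:Eb2}
\mathcal E_b=\frac1\Lambda+\frac1b\Big(J+\frac1{4\pi}\Big)+\frac{\Lambda Z}{b^2}+\frac{2\phi_0^2}\Lambda+r_0^2 .
\end{equation}

\begin{prop}[\cite{OAI}]\label{p:minorant}
For every $s>0$ there is a real radial Schwartz function $M_s$ on $\R^2$ such that $g_s:=H_s-M_s\ge0$ and $\widehat M_s\ge0$, with $g_s=0$ on $L_1\setminus\{0\}$ and $\widehat M_s=0$ on $L_1^*\setminus\{0\}$.
\end{prop}

Poisson summation gives $g_s(0)+\widehat M_s(0)=\Theta(s)$. Since $\widehat M_s(0)\le\int H_s=1$ and $H_s(0)\le\Theta(s)$, we also have $M_s\le M_s(0)\le1$. These facts extend the linear programming bound from points to measures.

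\begin{lem}\label{l:LP}
Let $\mu_1,\dots,\mu_b$ be compactly supported positive measures on $\C$ of total mass one, and let $\mu$ be the projection of their sum to $T$. Then $Q_s(\mu):=b\sum_{k\ne0}e^{-s|k|^2/b}|\hat\mu(k)|^2$ satisfies
\begin{align*}
Q_s(\mu)\ge{}&b^2\sum_i\iint\big(H_s(\sqrt b(x-y))-H_s(0)+\Theta(s)-1\big)d\mu_id\mu_i\\
&+b^2\sum{}'\iint g_s(\sqrt b(x-y-\gamma))\,d\mu_id\mu_j+b\sum_{k\ne0}\widehat M_s(k/\sqrt b)|\hat\mu(k)|^2,
\end{align*}
where $\sum'$ runs over all $i,j\in[b]$ and $\gamma\in\Gamma$ with $(j,\gamma)\ne(i,0)$.
\end{lem}

\begin{proof}
Let $\kappa_i$ be the mass of $b\mu_i$. Split $H_s=g_s+M_s$ and evaluate the second part in Fourier space. Then $Q_s(\mu)$ equals the second line plus $b^2\sum_i\iint g_s(\sqrt b(x-y))\,d\mu_id\mu_i-b(1-\widehat M_s(0))$. Now use $g_s\ge H_s-H_s(0)+g_s(0)$, $g_s(0)=\Theta(s)-1+(1-\widehat M_s(0))$, and $\sum\kappa_i^2\ge b$.
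\end{proof}

Consider next a periodic set of points $z_j$ with periodic charges $\kappa_j>0$. Suppose that a period cell has area $b$ and contains the points $z_1,\dots,z_b$, and that $\sum_{i\in[b]}\kappa_i=b$. Its \emph{excess} is
\[
\cD(s)=\sum_{i\in[b]}\sum_j\kappa_i\kappa_jH_s(z_i-z_j)-b-(\Theta(s)-1)\sum_{i\in[b]}\kappa_i^2 .
\]
Lemma~\ref{l:LP}, applied to masses $\kappa_i/b$ at the points $z_i/\sqrt b$, bounds $\cD(s)$ from below by the second line there. In particular $\cD\ge0$.

We call the set \emph{labeled} if its points are $z(\ell)=B\ell+\bu(\ell)$, $\ell\in L_1$, where $\det B=1$, the period lattice is $B\Gamma'$ for a sublattice $\Gamma'\subset L_1$ of index $b$, and $\bu$ is $\Gamma'$-periodic. We extend $z$ and $\bu$ affinely to the triangles of $L_1$. Integrating over $\C/\Gamma'$, we put
\[
N_0=b(|B|^2-2)+\int|\nabla\bu|^2=\int\big(|\nabla z|^2-2\det\nabla z\big).
\]

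\begin{lem}\label{l:coercive}
There are $s_0,\delta_0>0$ such that, if a labeled set has $\operatorname{dist}(\nabla z,SO(2))\le\delta_0$ and $|\kappa-1|\le\delta_0$ everywhere, then $\cD(s)\ge cN_0-C\sum_{i\in[b]}(\kappa_i-1)^2$ for $s\in[s_0,2s_0]$.
\end{lem}

\begin{proof}
For $i\in L_1/\Gamma'$ and $\ell\in L_1$, let $e_{i\ell}=|z(i+\ell)-z(i)|^2-|\ell|^2$. The corresponding term of $\cD$ is $H_s(\ell)e^y$ with $y=\log(\kappa_i\kappa_{i+\ell})-e_{i\ell}/4s$. We use $e^y\ge1+y$ in general. When $|\ell|=d$ we use $e^y\ge1+y+y^2/4$, which is valid if $\delta_0$ is small in terms of $s_0$. Since $\sum\log\kappa_i\ge-\sum(\kappa_i-1)^2$, we get
\[
\cD(s)\ge\frac{H_s(d)}{128s^2}\sum_{i,\,|\ell|=d}e_{i\ell}^2-\frac1{4s}\sum_{i,\ell}H_s(\ell)e_{i\ell}-C(s)\sum_i(\kappa_i-1)^2 .
\]
The sum of $e_{i\ell}$ over $i$ is $b(|B\ell|^2-|\ell|^2)+\sum_i|\bu(i+\ell)-\bu(i)|^2$. Summed over the six rotations of $\ell$, this is at most $C|\ell|^2N_0$. On each triangle, $|\nabla z|^2-2\det\nabla z\le C\operatorname{dist}(\nabla z,SO(2))^2$, which is at most $C$ times the sum of $e_{i\ell}^2$ over the edges. Finally, $\sum|\ell|^2H_s(\ell)\le CH_s(d)$ for $s\le1$. The first two terms are therefore at least $H_s(d)(cs^{-2}-Cs^{-1})N_0$, and we take $s_0$ small.
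\end{proof}

\begin{lem}\label{l:rigid}
Consider a sequence of such periodic sets with $b\to\infty$. Suppose that the points are uniformly separated, $\sum_{i\in[b]}(\kappa_i-1)^2\to0$, and $\cD\to0$ in $L^1_{loc}(0,\infty)$. Then, along a subsequence, the sets can be labeled with $N_0\to0$.
\end{lem}

\begin{proof}
We may assume that $\cD(s)\to0$ for almost every $s$. Fix such an $s$. By Lemma~\ref{l:LP}, $\sum_{j\ne i}\kappa_jg_s(z_i-z_j)\to0$ uniformly in $i$. By the same lemma, Poisson summation, and the Cauchy--Schwarz inequality,
\[
\Big|\sum_j\kappa_jM_s(z-z_j)-\widehat M_s(0)\Big|^2\le\cD(s)\sum_{\text{periods }\gamma}M_s(\gamma)\to0
\]
uniformly in $z$. Adding these, $\sum_j\kappa_jH_s(z_i-z_j)\to\Theta(s)$ uniformly in $i$.

Let $\mathcal Z$ be any local limit of translates of our sets. For every $z\in\mathcal Z$ we have $\sum_{z'\in\mathcal Z}H_s(z-z')=\sum_{L_1}H_s(\ell)$ for almost all $s$. By uniqueness of Dirichlet series, the distances from $z$ to the points of $\mathcal Z$ are those of $L_1$, with multiplicity. Thus $z$ has six neighbors at distance $d$. They are at mutual distances at least $d$, so they form a regular hexagon.

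It follows that every $z_i$ has exactly six neighbors within distance $3d/2$, and that they form a regular hexagon of side $d$ up to a uniform error $o(1)$. Joining neighbors triangulates the plane with all degrees equal to six. Making the triangles equilateral produces a complete, simply connected flat surface, which is the plane tiled by $L_1$. The periods act on it by orientation-preserving isometries without fixed points, hence by translations. This gives a labeling to which Lemma~\ref{l:coercive} applies, so $N_0\to0$.
\end{proof}

\section{Hexagonal arrays}\label{s:arrays}
Here we construct the candidate maximizers by a nonlinear version of Rayleigh's method \cite{Ra}. Fix a triangular lattice $\Gamma_0$ of covolume one, and let $\pm\xi_1,\pm\xi_2,\pm\xi_3$ be the shortest vectors of $\Gamma_0^*$. Put
\[
R(x)=\operatorname{diag}(e^{i\xi_j\cdot x}),\qquad\be=3^{-1/2}(1,1,1),\qquad\bn=e^{i\theta},\qquad V(\theta)=3^{-1/2}(i\,\xi_j\cdot\bn)_j .
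\]
We denote the mean in $\theta$ by $\langle\cdot\rangle$, and identify a function of $\theta$ with its product with $d\theta/2\pi$. Note that $V\cdot\be=0$ and $\langle|V|^2\rangle=\Lambda/2$.

Rotation by $\pi/3$ permutes the six functions $e^{\pm i\xi_j\cdot x}$ cyclically. Hence $R(e^{i\pi/3}x)\be=\mathsf QR(x)\be$ for an orthogonal map $\mathsf Q$ whose fixed space is $\R\be$. We call $f(\theta)\in\C^3$ \emph{equivariant} if $f(\theta+\pi/3)=\mathsf Qf(\theta)$. In that case $\langle f\rangle\in\R\be$.

For $\vartheta\in\R$, let $L=b^{-1/2}e^{-i\vartheta}\Gamma_0$. We call $\vartheta$ \emph{admissible} if $\Gamma_0\subset L$, that is, if $\sqrt b\,e^{i\vartheta}=m+ne^{i\pi/3}$ with $m,n\in\Z$.

\begin{prop}\label{p:array}
Let $b$ be large, $r\in[r_0/2,2r_0]$, and $\beta=br$. There are a number $\lambda$, a real $\pi/3$-periodic function $w$, and equivariant functions $f$ and $\ba$, depending smoothly on $(r,\vartheta)$, with the following properties.
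\begin{enumerate}
\item[(a)] We have $|f|=1$, $\langle w\rangle=1$, and $\langle\ba\rangle=0$. The functions $w-1$, $b(f-\be)-2\beta V$, and $\ba-4\pi\beta V/\Lambda$ are $O(b^{-1}\log b)$ in every $C^l$ norm.
\item[(b)] Let $\vartheta$ be admissible, and let $\Omega\subset\C/\Gamma_0$ be the complement of the disks $B(\ell,r)$, $\ell\in L$. On the circle about $\ell$, put $\mu=w/b$ and $\nu=R(\ell)(wf+\ba)/b$. On that circle, $U=G*\nu$ equals $\lambda R(\ell)f$, and its flux out of the disk is $R(\ell)\ba/b$. The components of $U$ span the first eigenspace of $(\Omega,\mu)$, which has dimension six, and $\sigma(\Omega,\mu)=1/\lambda$.
\item[(c)] With $\phi=\pi br^2$,
\[
\lambda=\frac1\Lambda+\frac1b\Big(W-\frac{\log(\sqrt b\,r)}{2\pi}\Big)+\frac{2\phi}\Lambda+\frac{\Lambda Z}{b^2}+\frac{2\phi^2}\Lambda+r^2+O(b^{-3}\log b).
\]
\item[(d)] The function $\lambda$ is even and $\pi/3$-periodic in $\vartheta$. If $|r/r_0-1|\le c$, it is strictly decreasing on $[0,\pi/6]$.
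\end{enumerate}
\end{prop}

\begin{proof}
Put $\omega=wf+\ba$. The $j$th component of $U$ is the single layer potential of $\omega_j$ on $|x|=r$ for the kernel
\[
\sum_{k\in L^*}\frac{e^{i(k+\xi)\cdot x}}{|k+\xi|^2}=-\frac{\log|x|}{2\pi b}+h_\xi(x),\qquad\xi=\xi_j .
\]
This kernel is defined for every $\vartheta$. The function $h_\xi$ is harmonic near $0$, and in Appendix~\ref{s:bloch} we show that, for $|x|\le C/b$,
\begin{equation}\label{e:h}
\begin{gathered}
h_\xi(x)=h_0+ih_1\,\xi\cdot x+\frac{\Lambda|x|^2-2(\xi\cdot x)^2}{4\Lambda}+O(b^{-3}),\\
h_0=\frac1\Lambda+\frac Wb-\frac{\log b}{4\pi b}+\frac{\Lambda Z}{b^2},\qquad h_1=\frac1\Lambda-\frac1{4\pi b}.
\end{gathered}
\end{equation}
Let $\cK$ be the operator on the circle with kernel $\operatorname{diag}h_{\xi_j}(r\bn-r\bn')$. Let $\mathsf N$ multiply the Fourier mode $e^{il\theta}$ by $|l|$, and let $\mathsf P$ remove the mean. On the circle,
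\[
U=\mathcal S\omega:=-\frac{\log r}{2\pi b}\langle\omega\rangle+\frac{\mathsf N^{-1}\mathsf P\omega}{4\pi b}+\cK\omega .
\]
We want $|f|=1$, $\mathcal S\omega=\lambda f$, and $\ba=2\pi b\,\mathsf N(\lambda f)$. The last equation says that $\ba/b$ is the flux out of the disk. Write $f=\alpha\be+\tilde f/b$ with $\tilde f=\mathsf N^{-1}\ba/2\pi\lambda$. The equations for the unknowns $(w,\ba,\alpha,\lambda)$ become
\begin{subequations}\label{e:system}
\begin{align}
&\ba=\mathsf P(wf)+4\pi b\,\mathsf N\cK\omega, &&\alpha\lambda=\be\cdot\langle\mathcal S\omega\rangle,\label{e:sysa}\\
&\mathsf N\big(2\alpha\,\be\cdot\tilde f+|\tilde f|^2/b\big)=0, &&\alpha^2+\langle|\tilde f|^2\rangle/b^2=1.\label{e:sysb}
\end{align}
\end{subequations}
We take $w-1$ and $\ba$ with mean zero and with the stated symmetries, in the Banach algebra with norm $\sum2^{|l|}|\hat\omega(l)|$. By \eqref{e:h}, the system differs by $O(b^{-1}\log b)$, together with its derivatives, from
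\[
\ba=\alpha(w-1)\be+4\pi\alpha\beta V/\Lambda,\qquad\alpha\lambda=\alpha/\Lambda,\qquad\frac{\alpha}{\pi\lambda}\,\be\cdot\ba=0,\qquad\alpha^2=1 .
\]
The limit system has the solution $(1,4\pi\beta V/\Lambda,1,1/\Lambda)$. Its linearization there is invertible, since it determines the variations of $\alpha$, $\lambda$, $\be\cdot\ba$, $w$, and $\ba$ in turn. The implicit function theorem gives a locally unique solution of \eqref{e:system} satisfying (a).

For (b), the jump relation shows that the flux of $U$ out of $\Omega$ is $R(\ell)wf/b=\lambda^{-1}U\mu$. So the six real components of $U$ are eigenfunctions with eigenvalue $1/\lambda=\Lambda+o(1)$. They are independent by (a). It suffices to show that the seventh nonzero eigenvalue is at least $3\Lambda-o(1)$.

Harmonic extension into the disks at most doubles the energy of a function $u$. On each hexagonal cell of $L$, the trace inequality gives $\int|u-u_{\rm cell}|^2d\mu\le Cb^{-1}\log b\int_{\rm cell}|\nabla u|^2$, where $u_{\rm cell}$ is the mean over the cell. Hence $\mu$-orthonormal functions of bounded energy subconverge weakly in $H^1$ to $L^2$-orthonormal functions on the torus. The energy on $\Omega$ is lower semicontinuous in this limit because $\phi\to0$. The min-max principle gives the claim, since the seventh nonzero Laplace eigenvalue of $\C/\Gamma_0$ is $3\Lambda$.

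For (c), equations \eqref{e:sysb} give $\alpha=1+O(b^{-2})$ and $\be\cdot\tilde f=O(b^{-1})$. Hence $\langle\omega\rangle=\alpha\be+O(b^{-3}\log b)$. Inserting \eqref{e:h} and (a) in \eqref{e:sysa}, we find
\begin{align*}
\lambda&=h_0-\frac{\log r}{2\pi b}+h_1r\langle V\cdot\omega\rangle+O(b^{-3}\log b),\\
\langle V\cdot\omega\rangle&=2\langle V\cdot wf\rangle+4\pi b\langle V\cdot\cK\omega\rangle=2\Lambda r+4\pi b\Big(\frac{h_1\Lambda r}2+\frac{\pi br^3}2\Big)+O(b^{-2}\log b).
\end{align*}
Thus $h_1r\langle V\cdot\omega\rangle=2\phi/\Lambda+2\phi^2/\Lambda+r^2+O(b^{-3}\log b)$, which is (c).

The symmetries in (d) follow from local uniqueness. Differentiate $\mathcal S\omega=\lambda f$ in $\vartheta$ and pair with $\omega$. Since $\mathcal S$ and $\mathsf N$ are symmetric, $|f|=1$, and $\langle w\rangle=1$, we get $\partial_\vartheta\lambda=\langle\omega\cdot(\partial_\vartheta\cK)\omega\rangle$. In Appendix~\ref{s:bloch} we evaluate this as
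\begin{equation}\label{e:angle}
\partial_\vartheta\lambda=-b^{-4}\big(C(\beta)\sin6\vartheta+o(1)\big)\quad\text{in }C^1\text{ as a function of }\vartheta,
\end{equation}
where $C(\beta)$ is continuous and $C(br_0)>0$. By symmetry, the error term vanishes at the zeros of $\sin6\vartheta$. It is therefore $o(|\sin6\vartheta|)$, which proves (d).
\end{proof}

For each $\vartheta$, fix a radius $r_*$ that minimizes $\lambda$, compatibly with the symmetries in (d), and denote the corresponding objects by $\lambda_*,w_*,f_*,\ba_*,U_*$. By (c) and \eqref{e:Eb2},
\begin{equation}\label{e:rstar}
\log(r_*/r_0)=O(b^{-1}\log b),\qquad\lambda_*=\mathcal E_b+O(b^{-3}\log b).
\end{equation}

\section{Proof of Theorems \ref{t:main} and \ref{t:value}}\label{s:proof}
Throughout this section, we consider a sequence of competitors $(\Omega,\mu)$ with $b\to\infty$ and
\begin{equation}\label{e:hyp}
1/\sigma\le\mathcal E_b+o(b^{-2}).
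\end{equation}
We pass to subsequences freely. We do not assume that $b$ has the form \eqref{e:loesch}.

\subsection{Reduction to a Coulomb energy}
The first eigenvalue of $\mu$ on the closed torus $T$ is at least $\sigma\ge\Lambda-o(1)$. By \cite[Theorem~1.14]{KNPS}, if the first eigenvalues of such measures tend to the maximal value $\Lambda$, then the conformal classes subconverge, and the measures subconverge in $H^{-1}$, to those of a maximal metric. The only maximal metric is the flat equilateral one \cite{Na,CKM}. After a rotation we therefore have
\[
\Gamma=e^S\Gamma_0,\qquad\varepsilon\to0,\qquad\|\mu\|_{-1}\to0,
\]
where $S$ is symmetric with eigenvalues $\pm\varepsilon$.

Put $\xi_j^S=e^{-S}\xi_j$. There are unique weights $p_j$, smooth in $S$ and equal to $1/3$ at $S=0$, with $\sum p_j=1$ and $\sum p_j(\xi_j^S)^2=0$ in $\C$. Then
\[
\Phi=\big(\sqrt{p_j}\,e^{i\xi_j^S\cdot x}\big)_j\colon T\to\mathbb S^5
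\]
is conformal; compare \cite{MR}. Let $\Lambda_S=|\nabla\Phi|^2$. Taking the trace in $\sum p_j\xi_j\otimes\xi_j=\frac12\Lambda_Se^{2S}$ gives $\Lambda_S=\Lambda/\cosh2\varepsilon$. As in \cite{He,LY}, we balance $\Phi$ by a M\"obius transformation,
\[
f=\rho\,(\Phi-v)-v,\qquad\rho=\frac{1-|v|^2}{|\Phi-v|^2}=1+\psi+\psi^2-2|v|^2+O(|v|^3),\qquad\psi=2v\cdot\Phi .
\]
The equation $\bar f=0$ reads $\int\Phi\,d\mu=\frac53v+o(|v|)$. By the implicit function theorem it has a solution with $|v|\le C\|\mu\|_{-3}\to0$. Testing with $f$ gives $\sigma\le(\Lambda+o(1))(1-\phi)$, where $\phi=|D|$. So $\phi\to0$.

We apply Lemma~\ref{l:dual} with this $f$ and with $\bm=\chi\nabla f$, where $\chi=\frac2\Lambda1_D$. For a small constant $t_*>0$, put
\[
a(k)=\int_0^{t_*}(1+\Lambda_St)e^{-t|k|^2}dt,\qquad\|\mu\|_a^2=\sum_{k\ne0}a(k)|\hat\mu(k)|^2,
\]
and let $K_3(x,y)=-\sum_{\alpha,\alpha'}\partial_\alpha\partial_{\alpha'}G(x-y)\,\partial_\alpha f(x)\cdot\partial_{\alpha'}f(y)$ for $x\neq y$.

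\begin{lem}\label{l:reduction}
The kernel $K_3$ is uniformly bounded, and
\begin{equation}\label{e:reduction}
\frac1\sigma\ge\frac1\Lambda+\|\mu\|_a^2+\frac{2\phi}\Lambda+c\varepsilon^2+\iint K_3\,\chi\chi+\cR-C\|1_D\|_{-3}^2-o(\phi^2).
\end{equation}
\end{lem}

\begin{proof}
We estimate the three terms in the expansion of $\|f\mu-\dv\bm\|_{-1}^2$. Write $\mu'=\mu-dx$, and omit the superscript on $\xi_j^S$.

\emph{The boundary term.} Since $|f(x)-f(y)|^2=\rho(x)\rho(y)|\Phi(x)-\Phi(y)|^2$,
\[
\|f\mu\|_{-1}^2=\|\mu\|_{-1}^2+\iint K_1(x-y)\rho(x)\rho(y)\,d\mu\,d\mu,\qquad K_1(x)=G(x)\big(\Phi(x)\cdot\Phi(0)-1\big).
\]
With $\rho$ replaced by $1$, this is $\sum_kA(k)|\hat\mu(k)|^2$. Here $A(k)=\frac12\sum_{j,\pm}p_j|k\pm\xi_j|^{-2}>0$, with zero denominators omitted. Conformality gives
\[
A(k)=|k|^{-2}+\Lambda_S|k|^{-4}+(\Lambda^2+O(\varepsilon))|k|^{-6}+O(|k|^{-8}).
\]
So $A(k)\ge a(k)+c|k|^{-6}$ for all $k\ne0$ if $t_*$ is small. Moreover $A(0)\ge1/\Lambda_S\ge(1+2\varepsilon^2)/\Lambda$.

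We have $\hat K_1(k)=O(|k|^{-4})$ and $\|\mu\|_{-2}^2\le\|\mu\|_{-1}\|\mu\|_{-3}$. Restoring $\rho$ therefore adds
\[
2\hat K_1(0)\int(\rho-1)\,d\mu+\int(K_1*\psi)\,(2\,d\mu'+\psi\,dx)+o(\|\mu\|_{-3}^2).
\]
Up to $o(1)$, we have $\Lambda\hat K_1(0)=1$ and $\Lambda A(\xi_j)=\frac16(\frac14+\frac23+2)=\frac{35}{72}$, so that $\Lambda\hat K_1(\xi_j)=-\frac{37}{72}$. By the balancing equation, the part of $\mu'$ with frequencies $\pm\xi_j$ is $5\psi+o(|v|)$. Also $2|v|^2=(3+o(1))\int\psi^2$. The added quantity is thus $\frac1\Lambda(6-11\cdot\frac{37}{72})\int\psi^2+o(\|\mu\|_{-3}^2)$, and $6-11\cdot\frac{37}{72}=\frac{25}{72}>0$. Hence
\begin{equation}\label{e:I1}
\|f\mu\|_{-1}^2\ge1/\Lambda+\|\mu\|_a^2+c(\varepsilon^2+\|\mu\|_{-3}^2).
\end{equation}

\emph{The term from the holes.} The part of $\partial_\alpha f(x)\cdot\partial_{\alpha'}f(y)$ that is symmetric in $\alpha,\alpha'$ is also symmetric in $x,y$. By conformality it is a multiple of the identity up to $O(|x-y|^2)$. So $K_3$ is bounded, and
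\begin{equation}\label{e:I3}
\|\dv\bm\|_{-1}^2=\frac12\int|\bm|^2+\iint K_3\,\chi\chi .
\end{equation}

\emph{The cross term.} This is $2\iint K_2(x,y)\chi(y)\,d\mu(x)\,dy$, where $K_2=\nabla_yG(x-y)\cdot\nabla_y(f(x)\cdot f(y))$. Let $K_2^0$ be the same kernel for $v=0$. It is a convolution kernel with mean one, and for large $k$ its Fourier coefficients are
\[
\sum_jp_j\,\Re\frac{\xi_j^2}{\xi_j^2-k^2}=O(\varepsilon|k|^{-4}+|k|^{-6}).
\]
The kernels $(K_2-K_2^0)/|v|$ are bounded, and equicontinuous away from the diagonal. As $\mu'\to0$ weakly, the contribution of $\mu'$ to the cross term is at most
\begin{equation}\label{e:err}
C\|1_D\|_{-3}\|\mu\|_{-3}+o(\phi)(\varepsilon+\|\mu\|_{-3})
\end{equation}
in absolute value. The contribution of $dx$, minus $\frac12\int|\bm|^2$, is the integral over $D$ of
\[
\frac4\Lambda\nabla f\cdot\nabla(G*f)-\frac2{\Lambda^2}|\nabla f|^2 .
\]
At $v=0$ this equals $4/\Lambda-2\Lambda_S/\Lambda^2\ge2/\Lambda$. By equivariance under translations, its part linear in $v$ has only the frequencies $\pm\xi_j$. So the integral is at least $2\phi/\Lambda$, up to another error of the form \eqref{e:err}. We absorb these errors in \eqref{e:I1} by Young's inequality.
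\end{proof}

\subsection{Exclusion of defects}
Regard $\eta_i=b\mu_i$ as a measure in $\theta$, with mass $\kappa_i$, and let $\tau_i=\log(r_i/r_0)$. With $\|\eta\|_*^2=\sum_{l\ne0}|\hat\eta(l)|^2/4\pi|l|$, we have
\[
b^2\iint\Big(W-\frac{\log(\sqrt b|x-y|)}{2\pi}\Big)d\mu_id\mu_i=\kappa_i^2\Big(J-\frac{\tau_i}{2\pi}\Big)+\|\eta_i\|_*^2 .
\]
Since $\sum\kappa_i=b$,
\begin{equation}\label{e:Ei}
\sum_i\kappa_i^2\Big(J-\frac{\tau_i}{2\pi}\Big)+\frac{2b^2\phi}\Lambda=b\Big(J+\frac1{4\pi}\Big)+\sum_iE_i,\qquad E_i:=J(\kappa_i-1)^2+\frac{e^{2\tau_i}-1-2\kappa_i^2\tau_i}{4\pi}.
\end{equation}
Put $\Psi(y)=e^y-1-y$. The last numerator is $\kappa^2\Psi(2\tau-\log\kappa^2)-(\kappa^2\log\kappa^2-\kappa^2+1)$. If $\kappa\le b^{1/4}$, the second bracket is at most $(\kappa-1)^2(C+\frac12\log b)$. Hence
\begin{equation}\label{e:Eilow}
E_i\ge c(\kappa_i-1)^2\log b+c\,\kappa_i^2\,\Psi(2\tau_i-\log\kappa_i^2)\qquad\text{if }\kappa_i\le b^{1/4}.
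\end{equation}

\begin{lem}\label{l:apriori}
We have $\sum_i\big((\kappa_i-1)^2\log b+\tau_i^2+\|\eta_i\|_*^2\big)\le C$. The centers $x_i$ are at mutual distances at least $c/\sqrt b$.
\end{lem}

\begin{proof}
By \eqref{e:hyp} and \eqref{e:reduction},
\begin{equation}\label{e:crude}
\int_0^{bt_*}Q_s(\mu)\,ds+\frac{2b^2\phi}\Lambda\le b\Big(J+\frac1{4\pi}\Big)+C+Cb^2\phi^2 .
\end{equation}
As $\phi\to0$, this gives $\phi\le Cb^{-1}\log b$. In particular $\tau_i\le\frac12\log b+C\log\log b$.

For $s\le s_1:=b^{1/10}$ we use Lemma~\ref{l:LP} and \eqref{e:W}. The tail $s>s_1$ in \eqref{e:W} is harmless, because $H_s\le H_s(0)$ and $\Theta(s)-1$ decays exponentially.

For $s_1\le s\le s_1^2$ we write $Q_s(\mu)=b\int_T(H_{s/2b}*\mu-1)^2$. Call a hole \emph{heavy} if $\kappa_i>b^{1/4}$. For a heavy hole, $H_{s/2b}*\mu_i\ge c\kappa_i/s\ge2$ on a disk of area $s/b$. Since $y\mapsto(y-1)_+^2$ is superadditive, $Q_s(\mu)\ge c\sum_{\rm heavy}\kappa_i^2/s$. Now \eqref{e:Ei} and \eqref{e:crude} give
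\[
\sum_i(E_i+\|\eta_i\|_*^2)+c\log b\sum_{\rm heavy}\kappa_i^2+b^2\sum{}'\int_0^1\!\!\iint g_s(\sqrt b(x-y-\gamma))\,d\mu_id\mu_j\,ds\le C+Cb^2\phi^2 .
\]
The right side is at most $C\log^2b$. A heavy hole has $E_i\ge-C\kappa_i^2\log\log b$, so it contributes at least $\sqrt b$ to the left side. The other contributions are nonnegative by \eqref{e:Eilow}. So there are no heavy holes.

From \eqref{e:Eilow} and $e^y\le C(1+\Psi(y))$ we next get $\sum e^{2\tau_i}\le Cb$, that is, $\phi\le C/b$. The right side is therefore bounded, and the first claim follows from \eqref{e:Eilow}. The second follows because $g_s\ge(H_s-1)_+$, so that $\int_0^1g_s(z)\,ds\to\infty$ as $z\to0$.
\end{proof}

We can now evaluate every term of \eqref{e:reduction} up to $o(b^{-2})$.

\begin{prop}\label{p:nodefect}
For large $b$ there is an admissible angle $\vartheta$, so $b$ has the form \eqref{e:loesch}. The centers can be written as $x_i=e^S\ell_i+\bu_i/\sqrt b$, where $\ell_i$ runs over $L/\Gamma_0$ and $\bu$ is a periodic function on $L_1=\sqrt bL$, with
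\[
b^2\varepsilon^2+\int|\nabla\bu|^2+\sum_i\big((\kappa_i-1)^2+\tau_i^2+\|\eta_i\|_*^2\big)\to0 .
\]
\end{prop}

\begin{proof}
Let $y_i$ and $\var_i$ be the barycenter and the variance of the probability measure $b\mu_i/\kappa_i$. By Lemma~\ref{l:apriori}, $\phi=(1+o(1))\phi_0$, and the measures $1_D\,dx/\phi$ and $\sum\kappa_i\var_i\delta_{y_i}/br_0^2$ converge weakly to $dx$. So $\|1_D\|_{-3}=o(1/b)$. Taking $\chi=1$ in \eqref{e:I3} shows that $\iint K_3\to\Lambda/2$. Hence
\begin{equation}\label{e:term1}
\iint K_3\,\chi\chi=2\phi_0^2/\Lambda+o(b^{-2}).
\end{equation}

To estimate $\cR$, let $\zeta(x)=\nabla f(x_i)(x-y_i)$ on $\partial D_i$. It has mean zero for each $\mu_i$, so
\[
\cR\ge2\int(u-f/\sigma)\cdot\zeta\,d\mu-\frac1\sigma\int|\zeta|^2d\mu,\qquad\int|\zeta|^2d\mu=\frac{\Lambda r_0^2}2+o(b^{-2}).
\]
Let $\Pi_i$ be the projection on the image of $\nabla f(x_i)$, and note that $\Pi_if(y)=O(|y-x_i|)$. On $D_i$ we split $u$ into four parts.
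\begin{itemize}
\item The potential of $f\mu_i$ contributes at most $Cr_i^2\iint|G|\,d\mu_id\mu_i=O(b^{-4}\log b)$ to $\int u\cdot\zeta\,d\mu_i$.
\item For the potential of $f(\mu-\mu_i)$, the kernel $\Pi_if(y)\otimes\nabla G(x-y)$ is bounded. By weak convergence, the projected gradient is $\nabla f(x_i)/\Lambda+o(1)$, uniformly in $i$.
\item The potential of $-\dv(\bm1_{D_i})$ has gradient $\bm/2+o(1)=\nabla f(x_i)/\Lambda+o(1)$.
\item The potential of the rest of $-\dv\bm$ has gradient $O(b^{-1}\log b)$, by separation.
\end{itemize}
It follows that $\int(u-f/\sigma)\cdot\zeta\,d\mu=\Lambda^{-1}\int|\zeta|^2d\mu+o(b^{-2})$, and
\begin{equation}\label{e:term2}
\cR\ge r_0^2/2-o(b^{-2}).
\end{equation}

The kernel of $\|\cdot\|_a^2$ is $G_a=G+\Lambda_SG*G+(\text{smooth})$. In the interaction of $\mu_i$ with itself, we replace $G_a+\frac1{2\pi}\log|x|$ by its value at $0$. The total error is $O(b^{-3}\log b)$. For $i\ne j$ we expand $G_a$ about $y_i-y_j$. The linear terms vanish, and by separation the cubic remainders sum to $O(b^{-5/2})$. The traceless part of the covariance of $b\mu_i/\kappa_i$ is $O(b^{-2}\|\eta_i\|_*)$, so these parts contribute $O(b^{-5/2}\log b)$. The trace parts contribute
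\[
\frac1{2b^2}\sum_{i\ne j}\kappa_i\kappa_j\var_i\,\Delta G_a(y_i-y_j)=\frac{r_0^2}2+o(b^{-2}),
\]
because, away from $0$, the function $\Delta G_a$ has mean one and only a logarithmic singularity.

What remains is the energy of point charges. Let $\cD$ be the excess of the points $\sqrt b\,y_i$ with charges $\kappa_i$. By \eqref{e:W},
\begin{equation}\label{e:term3}
b^2\|\mu\|_a^2=\sum_i\Big[\kappa_i^2\Big(J-\frac{\tau_i}{2\pi}+\frac{\Lambda_SZ}b\Big)+\|\eta_i\|_*^2\Big]+\int_0^{bt_*}\Big(1+\frac{\Lambda_Ss}b\Big)\cD(s)\,ds+\frac{b^2r_0^2}2+o(1).
\end{equation}
We insert \eqref{e:term1}--\eqref{e:term3} in \eqref{e:reduction}. By \eqref{e:Ei}, the constants add up to $\mathcal E_b$ in the form \eqref{e:Eb2}. So \eqref{e:hyp} yields
\[
cb^2\varepsilon^2+\sum_i(E_i+\|\eta_i\|_*^2)+\int_0^{bt_*}\cD(s)\,ds\le o(1).
\]

By Lemma~\ref{l:rigid}, the points $\sqrt b\,y_i$ can be labeled with $N_0\to0$. Then $\Gamma'=\sqrt b\,B^{-1}e^S\Gamma_0$, and $B^{-1}e^S$ is within $o(b^{-1/2})$ of a rotation. The image of a basis $\gamma,e^{i\pi/3}\gamma$ of $\Gamma_0$ is therefore a basis $\gamma_1,\gamma_2$ of $\Gamma'$ with $\gamma_2-e^{i\pi/3}\gamma_1=o(1)$. This vector lies in $L_1$, so it vanishes. Thus $B^{-1}e^S$ is exactly a rotation. After rotating $L_1$, we have $B=e^S$ and $\Gamma_0\subset L:=L_1/\sqrt b$. Finally, $|x_i-y_i|\le C\|\eta_i\|_*/b$, so we may replace the barycenters by the centers.
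\end{proof}

\subsection{Exact comparison with the array}
Let $\vartheta$ be the angle given by Proposition~\ref{p:nodefect}.

\begin{prop}\label{p:exact}
If $1/\sigma\le\lambda_*$ and $b$ is large, then $(\Omega,\mu)$ is a translate of the array of Proposition~\ref{p:array} with radius $r_*$.
\end{prop}

\begin{proof}
We now write $r_i=r_*e^{\tau_i}$ and $b\mu_i=w_*+\eta_i$; as before, $\kappa_i$ is the mass of $b\mu_i$. After a translation, $\bu$ has mean zero. The competitor is described by $X=(S,\bu,\tau,\eta)$, a point of a linear space on which we use the norm
\[
N^2=b^2\varepsilon^2+\int|\nabla\bu|^2+\sum_i\big(\tau_i^2+\|\eta_i\|_{H^{-1/2}}^2\big).
\]
By Propositions~\ref{p:array}(a) and~\ref{p:nodefect} and by \eqref{e:rstar}, we have $N\to0$. We must show that $X=0$.

\emph{Step 1: transplantation.} Let $R_i=\operatorname{diag}\big(\sqrt{3p_j}\,e^{i\xi_j^S\cdot x_i}\big)$. Define $f=R_if_*(\theta)$ on $\partial D_i$, and $\bm=R_i(\nabla U_*)\big(e^{-\tau_i}(x-x_i)\big)$ on $D_i$. Then $\nu=f\mu-\dv\bm$ is carried by the circles, and on $\partial D_i$
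\begin{equation}\label{e:omegai}
\nu=R_i\omega_i/b,\qquad\omega_i=(w_*+\eta_i)f_*+e^{\tau_i}\ba_* .
\end{equation}
Put $u=G*\nu$. Lemma~\ref{l:dual}, applied to $f-\bar f$, gives
\begin{equation}\label{e:local0}
0\ge\|\nu\|_{-1}^2-\int|\bm|^2-\lambda_*\int|f|^2d\mu-2|\bar f||\bar u| .
\end{equation}

Let $t_1=s_1/b$, where $s_1=b^{1/10}$. Split $G=Y-t_1+G_1$, where $Y$ is the periodization of $Y_{t_1}(x)=Y_{s_1}(\sqrt b\,x)$ and $\hat G_1(k)=e^{-t_1|k|^2}/|k|^2$ for $k\neq0$. Write the frequencies of the component $\nu_j$ as $e^{-S}(\xi_j+k)$ with $k\in\Gamma_0^*$. The $G_1$-energy of $\nu$ then has three parts. The part with $k\in L^*\setminus\{0\}$ is denoted by $\mathcal B$, and the part with $k\notin L^*$ by $\Xi$. For any real $q$, the part with $k=0$ is at least
\[
2q\int\Phi\cdot d\nu-q^2\Lambda_S',\qquad\Lambda_S'=\sum_jp_j/\hat G_1(\xi_j^S).
\]
By equivariance, there is a constant $q=1/\Lambda+o(1)$ that gives equality at $X=0$. We fix this $q$ and define
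\[
\cH(X)=b^2\Big(\iint Y\,d\nu\cdot d\nu+2q\int\Phi\cdot d\nu-q^2\Lambda_S'+\mathcal B-\int|\bm|^2-\lambda_*\int|f|^2d\mu\Big).
\]
This is a smooth function on a ball $N\le c$, and \eqref{e:local0} implies
\begin{equation}\label{e:local1}
0\ge\cH(X)+b^2\big(\Xi-t_1|\bar f|^2-2|\bar f||\bar u|\big).
\end{equation}

\emph{Step 2: $\cH$ vanishes to second order at $0$.} First, $\cH(0)=b^2(\int_\Omega|\nabla U_*|^2-\lambda_*)=0$. The function $\cH$ is invariant under translations by $L$ and rotation by $\pi/3$. So it suffices to differentiate in the invariant directions. These have $S=0$, $\bu=0$, a common $\tau$, and a common $\pi/3$-periodic $\eta$ of mass zero. Along them $\bar f=0$ and $\Xi=0$.

In the direction $\eta$, the derivative is $2b^2\int U_*\cdot f_*\,d\eta=2b^2\lambda_*\int d\eta=0$. Along the curve of arrays of radius $r$, Lemma~\ref{l:dual} gives $\cH\le b^2(\lambda(r)-\lambda_*)$, with equality at $r_*$. Since $\lambda'(r_*)=0$, this derivative vanishes too. Hence $d\cH(0)=0$.

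\emph{Step 3: the Hessian.} Let $\cD$ be the excess of the points $z_i=\sqrt b\,x_i$, and let $E_i$ be given by the formula in \eqref{e:Ei}. Put
\[
\cM(X)=\int_0^{s_1}\cD(s)\,ds+\sum_i(E_i+\|\eta_i\|_*^2)+\frac{2b^2\varepsilon^2}\Lambda .
\]
Then $\cM(0)=0$. Since $\cD\ge0$ and $J\to\infty$, Lemma~\ref{l:coercive} gives $\cM\ge cN^2$ on the ball. We claim that the Hessian of $\cH-\cM$ is $o(1)$ on the ball, with respect to the norm $N$.

The term $b^2\mathcal B$ and its derivatives are $O(b^Ce^{-cs_1})$. The term $-b^2q^2\Lambda_S'$ accounts for $2b^2\varepsilon^2/\Lambda$.

Consider next the terms of $\cH$ that involve a single hole. By \eqref{e:omegai}, Proposition~\ref{p:array}(a), and \eqref{e:W}, they are as follows, with errors $o(1)$ in $C^2$ as functions of $(\tau_i,\eta_i,S)$:
\begin{align*}
\text{from }\textstyle\iint Y\,d\nu\cdot d\nu:&\quad\kappa_i^2\Big(J-\frac{\tau_i}{2\pi}+\int_0^{s_1}(H_s(0)-\Theta(s)+1)\,ds\Big)+\|\eta_i\|_*^2+\frac{e^{2\tau_i}}{4\pi},\\
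\text{from }\textstyle2q\int\Phi\cdot d\nu:&\quad2qb\kappa_i+\frac{e^{2\tau_i}}{2\pi},\\
\text{from }\textstyle-\int|\bm|^2-\lambda_*\int|f|^2d\mu:&\quad-\frac{e^{2\tau_i}}{2\pi}-\lambda_*b\kappa_i .
\end{align*}
Here we used that $\be$ is real, $V$ is imaginary, and $2\pi b^2r_0^2/\Lambda=1/4\pi$. Up to affine functions, the sum is the part of $\cM$ that involves a single hole.

Finally, consider the interaction of the hole $i$ with the hole $i+\ell$, where $\ell\in L_1\setminus\{0\}$. Let $z=z_{i+\ell}-z_i$, so that $|\ell|/2\le|z|\le2|\ell|$. The interaction is
\[
\sum_j3p_j\,\Re\Big(e^{i\xi_j^S\cdot z/\sqrt b}\iint Y_{s_1}\big(z+\sqrt b(r_{i+\ell}\bn'-r_i\bn)\big)\,d\overline{\omega_{i,j}}\,d\omega_{i+\ell,j}\Big).
\]
It differs from the term $\kappa_i\kappa_{i+\ell}Y_{s_1}(z)$ of $\cM$ by $O(b^{-1/2}|\ell|e^{-c|\ell|^2/s_1}\log b)$. This holds in $C^2$ as a function of $z$, $S$, and the parameters of the two holes. A variation of norm one changes $z$ by $\delta z$ with $\sum_i|\delta z|^2\le C|\ell|^2$. The second variations of $z$ sum to at most $C|\ell|$. The Hessian of the sum of the differences is thus at most
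\[
Cb^{-1/2}\log b\sum_\ell|\ell|^3e^{-c|\ell|^2/s_1}\le Cb^{-1/4}\log b .
\]
This proves the claim. Together with Step 2, it gives $\cH(X)\ge cN^2$.

\emph{Step 4: the balancing terms.} For fixed $k\in\Gamma_0^*\setminus\{0\}$,
\[
\hat\nu_j\big(e^{-S}(\xi_j+k)\big)-\sqrt{p_j}\,\hat\mu(e^{-S}k)=\frac1b\sum_ie^{-ie^{-S}k\cdot x_i}F(\tau_i,\eta_i,S),
\]
where $F=O(1/b)$ in $C^1$. The sum vanishes at $X=0$. By the Poincar\'e inequality, $\sum|\bu_i|^2\le CbN^2$. So the right side is $O(b^{-3/2}N)$. Taking $k=-\xi_j$ gives $|\bar f_j|=\sqrt{p_j}|\hat\mu(\xi_j^S)|+O(b^{-3/2}N)$. Keeping only $k=\pm\xi_1,\pm\xi_2,\pm\xi_3$ in $\Xi$, and recalling that $\Lambda A(\xi_j)\to\frac{35}{72}$, we find
\[
\Xi\ge\Big(\frac{35}{12}-o(1)\Big)\frac{|\bar f|^2}\Lambda-o(N^2/b^2).
\]

We split $\bar u=\iint G\,d\mu\,d\nu$ in the same way. The constant $-t_1$ and the terms with $k=0$ contribute at most $(1+o(1))|\bar f|/\Lambda+o(N/b)$. The terms with $k\notin L^*$ contribute at most $\|\mu\|_{-1}\sqrt\Xi=o(\sqrt\Xi)$. The remaining two parts vanish at $X=0$. The one with $k\in L^*\setminus\{0\}$ has derivative $O(b^Ce^{-cs_1})$. The one from $Y$ is a sum over pairs as in Step 3, with derivative $O(b^{-3/2}s_1^{3/2}\log b)$. Thus
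\[
|\bar u|\le(1+o(1))|\bar f|/\Lambda+o(\sqrt\Xi)+o(N/b).
\]
Since $\frac{35}{12}>2$, the last term of \eqref{e:local1} is at least $-o(N^2)$. So $0\ge(c-o(1))N^2$, and $X=0$.
\end{proof}

\subsection{Conclusion of the proofs}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Up to rotations and reflections, the admissible angles are $\vartheta=\arg(m+ne^{i\pi/3})\in[0,\pi/6]$, with $m,n$ as in \eqref{e:loesch}. The angle increases with $n$. By Proposition~\ref{p:array}(d) and \eqref{e:rstar}, $\lambda_*$ is smallest for the largest $n$, and only there. Call the corresponding array $(\Omega_b,\mu_b)$.

Suppose that for arbitrarily large $b$ some competitor has $\sigma\ge\sigma(\Omega_b,\mu_b)$ and is not $\sigma$-homothetic to this array. Then \eqref{e:hyp} holds by \eqref{e:rstar}, and $1/\sigma\le\lambda_*$ for every admissible angle. By Propositions~\ref{p:nodefect} and~\ref{p:exact}, the competitor is the array of radius $r_*$ for some admissible angle. That angle must be the optimal one, which is a contradiction. So $(\Omega_b,\mu_b)$ is the unique maximizer. The multiplicity is given by Proposition~\ref{p:array}(b).

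It remains to realize $\mu_b$ as Euclidean arclength. Let $\varphi$ be harmonic in $\Omega_b$ and equal to $\log w_*$ on each circle. Its fluxes through the circles are equal and sum to zero, so they vanish. Hence $\varphi=\Re P$ for a holomorphic function $P$ on the lift of $\Omega_b$ to $\C$. The periods of $\Im P$ define a rotation-invariant homomorphism $L\to\R$, which must be zero. So $P$ is $L$-periodic. Rotation by $\pi/3$ changes $P$ by a constant, and this constant is zero because the rotation has finite order.

Since $|\nabla\varphi|\le Cb^{-1}\log b/\operatorname{dist}(x,L)$, we may normalize $P$ to be $o(1)$ uniformly. Rotation multiplies the integral of $e^Pdz$ around a hole by $e^{i\pi/3}$, so this integral vanishes. Thus $F=\int e^Pdz$ is single-valued. It is injective, because $F'=1+o(1)$ and any two points of the domain are joined by a path at most $\pi/2$ times as long as their distance. With a suitable constant of integration, $F$ commutes with the rotation, and $F(z+\ell)=F(z)+(1+o(1))\ell$ with a factor independent of $\ell$. Finally, $|F'|=w_*$ on the circles. After a similarity, the image of $F$ is the domain \eqref{e:array}. Its holes have area fraction $(1+o(1))\phi_0$, and $\phi_0=\pi/(\sqrt3\,b)$.
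\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:value}]
The first statement follows from Theorem~\ref{t:main} and \eqref{e:rstar}. If the second failed, there would be competitors satisfying \eqref{e:hyp} along a sequence of integers not of the form \eqref{e:loesch}. This contradicts Proposition~\ref{p:nodefect}.
\end{proof}

\section{Discussion}\label{s:disc}
We have identified the maximizer of the first Steklov eigenvalue in genus one for all large $b=m^2+mn+n^2$, and we have shown that the size of $\Sigma(b)$ singles out these integers. There is also a geometric consequence. By \cite{FS}, some collection of first eigenfunctions of a maximizer defines a free boundary branched minimal immersion. Here the symmetry group acts irreducibly on the complexified first eigenspace. Averaging over the group shows that $U_*/\lambda_*$ is itself such an immersion into the unit ball of $\R^6$. It has area $\Sigma(b)/2$ and is equivariant under a group of order $6b$.

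Several questions remain open. Our proof uses compactness and gives no value for $b_0$. It would be useful to solve \eqref{e:system} numerically for small $b$ and to compare with the local maximizers of \cite{CO}. When $b$ is not of the form \eqref{e:loesch}, we do not identify the maximizer; strained lattices should then compete with lattices that have defects. Finally, in genus zero the holes cannot form a perfect lattice, and the Platonic configurations found numerically in \cite{OKO} are out of reach of our method.

\appendix
\section{Expanding the quasi-periodic Green's function}\label{s:bloch}
In this appendix, we prove \eqref{e:h} and \eqref{e:angle}. Choose coordinates in which $L^*$ has a real shortest vector. Then $\xi_j^6=\Lambda^3e^{6i\vartheta}$. For every $t>0$, Ewald's summation formula reads
\begin{equation}\label{e:ewald}
h_\xi(x)-\frac{\log|x|}{2\pi b}=\sum_{k\in L^*}\frac{e^{i(k+\xi)\cdot x-t|k+\xi|^2}}{|k+\xi|^2}+\frac1b\sum_{\ell\in L}e^{i\xi\cdot\ell}\,Y_t(x-\ell).
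\end{equation}
Taking $t=1/b$ shows that
\[
h_\xi(x)=\frac{e^{i\xi\cdot x}}{|\xi|^2}-\frac{\log b}{4\pi b}+\frac1bF\big(\sqrt b\,x,\xi/\sqrt b\big),
\]
where $F(z,\zeta)$ is real-analytic near $(0,0)$ and independent of $b$. It is invariant under simultaneous conjugation, and under simultaneous rotation by $\pi/3$. Its Taylor coefficients can be read off by letting $t\to0$ in \eqref{e:ewald}, since the terms with $\ell\ne0$ then tend to zero. We obtain
\[
F(z,\zeta)=W+\frac{|z|^2}4-\frac i{4\pi}z\cdot\zeta+Z|\zeta|^2+O(|z|^4+|\zeta|^4).
\]
Indeed, $F(z,0)$ is the regular part of the Green's function of $\C/L_1$. The mixed term comes from $t\sum_{L_1^*}e^{-t|k|^2}\to1/4\pi$, and the term in $|\zeta|^2$ from $\frac14\Delta|k|^{-2}=|k|^{-4}$. This proves \eqref{e:h}.

Changing $\vartheta$ rotates $z$ and $\zeta$ simultaneously. The monomials of lowest degree in $F$ that are affected are $z^l\zeta^{6-l}$ and their conjugates. They contribute $O(b^{-4})$ to $h_\xi$, and the higher ones contribute $O(b^{-5})$. Put $Z_s=\sum_{k\in L^*\setminus\{0\}}\cos(6\arg k)|k|^{-2s}$. For $l\le2$, dominated convergence in \eqref{e:ewald} shows that the coefficient of $x^l\xi^{6-l}$ is
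\[
\sum_{k\ne0}\frac{(i\bar k/2)^l}{l!}\,\frac{(-1)^l}{\bar k\,k^{7-l}}=\frac{(-i/2)^l}{l!}Z_{4-l}.
\]
So the relevant part of $h_\xi$ is the harmonic polynomial
\[
h^{(6)}(x)=2Z_4\Re\,\xi^6-iZ_3\Re(x\xi^5)-\tfrac14Z_2\Re(x^2\xi^4)+O(|x|^3).
\]

In $\partial_\vartheta\lambda=\langle\omega\cdot(\partial_\vartheta\cK)\omega\rangle$, we may replace $\omega$ by $\be+4\pi\beta V/\Lambda$, with an error $O(b^{-5}\log b)$ in $C^1$. Put $\delta=2\phi/\Lambda$. By the mean value property, the energy of this density for the kernel $h^{(6)}$ is
\[
(1-i\delta\,\xi\cdot\nabla)^2h^{(6)}(0)=\Big(2Z_4-2\delta Z_3+\frac{\delta^2}2Z_2\Big)\Re\,\xi^6 .
\]
This has the form $\frac16C(\beta)b^{-4}\cos6\vartheta$, which gives \eqref{e:angle}.

At $r=r_0$ we have $\delta=1/4\pi b$. Writing $|k|^2=\Lambda b\,n_k$, we get
\[
C(br_0)=\frac{72}\Lambda\cdot\frac16\sum_{k\ne0}\cos(6\arg k)\,\frac{(1-\pi n_k/\sqrt3)^2}{n_k^4}.
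\]
The shells $n_k=1,3,4$ have six points each, with $\cos(6\arg k)=1,-1,1$. They contribute $0.662\ldots-0.243\ldots+0.152\ldots>0.57$ to $\frac16\sum$. The remaining shells contribute, in absolute value, at most
\[
\frac{\pi^2}3\Big(\zeta(2)L(2,\chi_{-3})-1-\frac19-\frac1{16}\Big)<0.37,
\]
since $\zeta(2)L(2,\chi_{-3})<1.286$. Hence $C(br_0)>0$.

\end{document}
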